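\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\title{Computing $p$-norms of Non-negative Matrices\\ in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\norm}[2]{\lVert #1\rVert_{#2}}
\newcommand{\qtop}{q\mapsto p}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ot}{\widetilde{O}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\begin{document}
\maketitle

\begin{abstract}
The $\qtop$ norm of a matrix $A$ is the quantity
\[ \norm{A}{\qtop}=\max_{x\ne0}\frac{\norm{Ax}{p}}{\norm{x}{q}}. \]
Bhaskara and Vijayaraghavan gave a polynomial time approximation scheme for it
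when $A$ is non-negative and $p\le q$. For a matrix with $s$ non-zero entries
and relative error $\eps$, the best running times known throughout this range
are $\Ot(s/\eps)$ and $\Ot(s^{3/2}\log(1/\eps))$.

Our main result is an algorithm with expected running time
$\Ot(s\log(1/\eps))$ for all fixed $p\le q$, including the critical case
$p=q$. If $p$ and $q$ are part of the input, the time is
$\Ot(s\log^3(1/\eps))$, with no dependence on either. The algorithm follows a
path of fixed points using polylogarithmically many Newton steps, each of which
is a diagonally dominant linear system.

For matrices with arbitrary signs, we prove hardness of approximation within
$2^{(\log n)^{1-\eps}}$ for every pair $p,q$ for which no constant factor
algorithm is known, assuming that 3SAT with $m$ clauses has no
$2^{O(m^{1-\delta})}$ time algorithm for any $\delta>0$. For the $2\mapsto4$
norm, the earlier factor was about $2^{\sqrt{\log n}}$, under the Exponential
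Time Hypothesis.
\end{abstract}

\section{Introduction}
For $1\le p,q\le\infty$, the norm of a matrix $A$ as an operator from $\ell_q$
to $\ell_p$ is
\[ \norm{A}{\qtop}=\max_{x\neq0}f(x),\qquad\text{where }
   f(x)=\frac{\norm{Ax}{p}}{\norm{x}{q}}. \]
The case $p=q$ is called the matrix $p$-norm, and $p=q=2$ gives the top
singular value. Bhaskara and Vijayaraghavan~\cite{BV} showed that the
complexity of the problem depends sharply on the signs of the entries. For
$p\le q$ it is tractable on non-negative matrices, a fact they applied to
oblivious routing, while on general matrices it can be very hard to
approximate. This paper makes progress on both sides. Below, $A$ has at most $n$
rows and columns and $s$ non-zero entries, and $\Ot$ hides powers of $\log n$
only.

\paragraph{Known algorithms.}
Let $A$ be non-negative and $p\le q$. The algorithm in~\cite{BV} is Boyd's power
iteration~\cite{Boyd}, which is shown there to reach relative error $\eps$ in
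time polynomial in $n$ and $1/\eps$. Objois and Vladu~\cite{OV} improved this to
$\Ot(s/\eps)$. For high accuracy one can apply a cutting plane
method~\cite{JLSW} to Steinberg's convex formulation~\cite{Ste}. Very recently,
Pirazzini and Spielman~\cite{PS} obtained time $\Ot(s^{3/2}\log(1/\eps))$ by an
interior point method, which solves about $\sqrt s\log(1/\eps)$ Laplacian
systems. When $p<q$ strictly, power iteration is a contraction and converges
geometrically (see Gautier, Hein and Tudisco~\cite{GHT}). This guarantee
degrades as $q$ approaches $p$, and it gives nothing for the $p$-norm.

\paragraph{Known hardness.}
For general matrices the norm is easy to compute if $q=1$ or $p=\infty$, and it
has a constant factor approximation if $p\le2\le q$~\cite{Nes}. Suppose instead
that $1<p,q<\infty$ lie strictly on the same side of $2$. Then a factor
$2^{(\log n)^{1-\eps}}$ is impossible unless NP has quasi-polynomial time
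algorithms. This is due to~\cite{BV} for $p\le q$, and to Bhattiprolu et
al.~\cite{BGGLT}, with a randomized reduction, for $p>q$. Less is known in the
remaining range $q\le2\le p$. For the $2\mapsto4$ norm, Barak et al.~\cite{BBH}
ruled out a factor $2^{(\log n)^{1/2-\eps}}$ under the Exponential Time
Hypothesis (ETH); see~\cite{HT} for a recent account.

\subsection{Our Results}
\paragraph{Non-negative matrices.}
We show how to find a vector $x$ with $f(x)\ge(1-\eps)\norm{A}{\qtop}$ in
expected time $\Ot(s\log(1/\eps))$, for any fixed $p\le q$
(Theorem~\ref{thm:main}). This removes a factor $\sqrt s$ from the bound
of~\cite{PS}, and the dependence on $s$ is optimal up to logarithms. We also get
the bound $\Ot(s\log^3(1/\eps))$ uniformly over $1\le p\le q\le\infty$. Neither
bound involves a spectral gap or the sizes of the entries. In view of the
contraction mentioned above, what is new is the case $p=q$ and the uniform
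bound.

\noindent{\em Techniques.} We regularize the optimality conditions and take
logarithms. This gives an equation $y=T(y)+t$, whose solution yields a near
optimal vector once the parameter $t$ is large enough. The Jacobian of $T$ is
the transition matrix of a random walk that may die, and the error of the linear
approximation is at most the variance of one step of this walk. Solving a Newton
system adds up these errors over the lifetime of the walk, which can be very
long. However, an exact Newton step from a non-negative residual is a bounded
supermartingale along the walk, so its total variance is bounded whatever the
lifetime. Thus we can take steps of constant length in $\ell_\infty$, and the
path has only logarithmic extent in that norm.

\paragraph{Hardness of approximation.}
By \emph{weak ETH} we mean the assumption that for no $\delta>0$ can 3SAT
formulas with $m$ clauses be decided in time $2^{O(m^{1-\delta})}$. It is
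implied by ETH~\cite{IPZ}, and hypotheses of this kind have recently been put
forward as replacements for ETH~\cite{SH}. Under weak ETH we rule out a factor
$2^{(\log n)^{1-\eps}}$ in every case except $q=1$, $p=\infty$ and $p\le2\le q$
(Theorem~\ref{thm:hard}). So the factor of~\cite{BV} extends to all exponents
for which a constant factor is not already achievable. The statement is new for
$q\le2\le p$. Elsewhere it was known under weaker assumptions.

\paragraph{Comparison with previous work.}
Table~\ref{tab} collects the running times for non-negative matrices.

\begin{table}[h]
\centering
\caption{Time to reach relative error $\eps$ for non-negative $A$ and $p\le q$.}
\label{tab}
\vspace{6pt}
\begin{tabular}{|l|l|}
\hline
Power iteration \cite{BV} & $\mathrm{poly}(n,1/\eps)$\\
Cutting planes \cite{Ste,JLSW} & $\Ot((ns+n^3)\log(1/\eps))$\\
Objois and Vladu \cite{OV} & $\Ot(s/\eps)$\\
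Pirazzini and Spielman \cite{PS} & $\Ot(s^{3/2}\log(1/\eps))$\\
\hline
This paper, fixed $p,q$ & $\Ot(s\log(1/\eps))$\\
This paper, uniformly in $p,q$ & $\Ot(s\log^3(1/\eps))$\\
\hline
\end{tabular}
\end{table}

\paragraph{Discussion and open questions.}
We do not obtain hardness within a polynomial factor, nor NP-hardness of a
constant factor for the $2\mapsto4$ norm. Our hard instances have negative
entries, so the question in~\cite{BV} about non-negative matrices with $p>q$ is
also left open.

\subsection{Related work}
Laplacian solvers were first applied to this problem in~\cite{PS}.
Ahmadinejad et al.~\cite{AJSS} compute Perron eigenvalues in nearly linear time
by gradually moving a shift towards the eigenvalue, and our path is a non-linear
analogue of theirs. Liu, Sidford and Tu~\cite{LST} follow a path in
$\ell_\infty$ to scale $M$-matrices with polylogarithmically many Laplacian
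solves. In their problem the scaled inverse Hessian has $\ell_\infty$ operator
norm $O(1)$. For us the corresponding norm can be of order $1/\eps$ or more,
which is why we need the variance argument. That argument is an instance of the
classical energy inequality for bounded supermartingales. The one-sided behavior
of Newton's method on monotone convex maps is also classical (see,
e.g.,~\cite{EKL}).

The link between hypercontractive norms and product states comes from~\cite{BBH},
building on Harrow and Montanaro~\cite{HM}. Composing with Euclidean embeddings
to change exponents is an idea used in~\cite{BGGLT}. The trade-off between size
and gap in our reduction is modeled on Manurangsi's result for densest
subgraph~\cite{Man}.

\subsection{Paper Outline}
Section~\ref{sec:notation} fixes notation. The algorithm is described in
Section~\ref{sec:description}. We analyze one step in Section~\ref{sec:step}
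and count the steps in Section~\ref{sec:count}. Section~\ref{sec:hard}, which is
independent of Section~\ref{sec:algo}, contains the hardness result.

\section{Notation and Simplifications}\label{sec:notation}
Inequalities, squares and exponentials of vectors are taken coordinatewise, and
a scalar added to a vector is added to each coordinate. We write $p'$ for the
dual exponent of $p$. Running times count arithmetic operations on reals,
including $\exp$ and $\log$.

For the algorithm, let $0<\eps\le1/2$ and let $A\neq0$ be non-negative. After
deleting zero rows and columns and then padding, we may assume that $A$ is
$n\times n$ with $2\le n\le 2s$. Put
\[ \alpha=\frac1q,\qquad \beta=1-\frac1p,\qquad
   \gamma=1-\alpha-\beta=\frac1p-\frac1q\ge0,\qquad c=\min(\alpha,\beta). \]
By duality and non-negativity,
\begin{equation}\label{eq:bilinear}
\norm{A}{\qtop}=\max\Big\{\sum_{i,j}a_{ij}v_i^\beta u_j^\alpha~:~
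u,v\text{ probability vectors}\Big\}.
\end{equation}
For positive definite $B$ let $\norm{h}{B}=(h^TBh)^{1/2}$. The only algorithmic
tool that we import is the following.

\begin{fact}[Spielman and Teng \cite{ST}]\label{fact:solver}
Let $B$ be a positive definite, symmetric, diagonally dominant matrix with
$O(s)$ non-zero entries. Given $b$ and $0<\xi\le1/2$, one can find $\tilde h$
with $\norm{\tilde h-B^{-1}b}{B}\le\xi\norm{B^{-1}b}{B}$ in expected time
$\Ot(s\log(1/\xi))$.
\end{fact}

\section{A Path-Following Algorithm}\label{sec:algo}
View $A$ as a bipartite graph. Its vertex set $V$ consists of the $n$ rows and
the $n$ columns, and it has an edge $ij$ whenever $a_{ij}>0$. We use $i$ for
rows, $j$ for columns and $k$ for either. For $y\in\rr^V$ define
\[ w_{ij}=a_{ij}e^{\beta y_i+\alpha y_j},\qquad d_k=\sum_{ij\ni k}w_{ij},\qquad
   F(y)=\sum_{ij}w_{ij},\qquad T(y)_k=\log(1+d_k). \]
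Note that $d_k\le F(y)$, and that moving $y$ by $\eta$ in $\ell_\infty$ changes
each weight by a factor of at most $e^\eta$. We will solve the equation
\begin{equation}\label{eq:fixed}
y=T(y)+t.
\end{equation}
Call $t\in\rr$ \emph{feasible} if it has a solution. We will see in
\eqref{eq:compare} that the solution is then unique, and we denote it by
$y^*(t)$. The first lemma, a form of the Schur test, says that any solution with
large total weight determines the norm.

\begin{lemma}\label{lem:sandwich}
Let $y^*$ solve \eqref{eq:fixed} and let $F=F(y^*)$. Then
$\norm{A}{\qtop}\le e^{-(1-\gamma)t}F^\gamma$. If moreover $F\ge2n/\eps$ and
$\norm{y-y^*}{\infty}\le\eps/4$, then the vector $x_j=e^{\alpha y_j}$ satisfies
$f(x)\ge(1-\eps)\norm{A}{\qtop}$.
\end{lemma}
\begin{proof}
Let $z=e^{y^*}$, so that $z_k=e^t(1+d_k)$, and let
$U=e^{-(1-\gamma)t}F^\gamma$. For probability vectors $u,v$, H\"older's
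inequality and $d_k/z_k\le e^{-t}$ give
\[ \sum_{ij}a_{ij}v_i^\beta u_j^\alpha
 =\sum_{ij}w_{ij}\Big(\frac{v_i}{z_i}\Big)^\beta\Big(\frac{u_j}{z_j}\Big)^\alpha
 \le\Big(\sum_i\frac{d_iv_i}{z_i}\Big)^\beta
    \Big(\sum_j\frac{d_ju_j}{z_j}\Big)^\alpha F^\gamma\le U. \]
By \eqref{eq:bilinear}, this proves the first claim.

The sum of $z$ over the rows and its sum over the columns both equal
$Z=e^t(n+F)$. For $x_j^*=z_j^\alpha$ we have $\norm{x^*}{q}=Z^\alpha$ and
$F=\sum_iz_i^\beta(Ax^*)_i\le Z^\beta\norm{Ax^*}{p}$. Hence
\[ f(x^*)\ge\frac{F}{Z^{1-\gamma}}=U\Big(\frac{F}{n+F}\Big)^{1-\gamma}
   \ge(1-\eps/2)U. \]
Each $x_j$ is within a factor $e^{\eps/4}$ of $x_j^*$. As $A$ is non-negative,
$f(x)\ge e^{-\eps/2}f(x^*)\ge(1-\eps)U$.
\end{proof}

From here until the proof of Theorem~\ref{thm:main}, we assume $c>0$.

\subsection{Algorithm description}\label{sec:description}
The Jacobian $J$ of $T$ at $y$ is given by
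\[ (Jh)_k=\frac1{1+d_k}\sum_{ij\ni k}w_{ij}(\beta h_i+\alpha h_j). \]
It is the transition matrix of the following walk. From $k$, pick an incident
edge $ij$ with probability $w_{ij}/(1+d_k)$, and then go to $i$ with probability
$\beta$ or to $j$ with probability $\alpha$. In all remaining cases the walk
dies. This happens with probability $(1+\gamma d_k)/(1+d_k)\ge1/(1+F(y))$.
Therefore
\[ G=(I-J)^{-1}=I+J+J^2+\cdots \]
exists and is entrywise non-negative. The vector $\tau=G\one$ of expected
lifetimes satisfies $\norm{\tau}{\infty}\le1+F(y)$. The \emph{residual} and the
\emph{Newton step} for \eqref{eq:fixed} are
\[ r(y,t)=T(y)+t-y\qquad\text{and}\qquad h(y,t)=G\,r(y,t). \]

To apply $G$ quickly, we symmetrize. Let $\omega_k=\beta$ for rows and
$\omega_k=\alpha$ for columns, and set
\[ \pi_k=\omega_k(1+d_k),\qquad\kappa_k=\omega_k(1+\gamma d_k)\ge c,\qquad
   \Pi=\diag(\pi),\qquad B=\Pi(I-J). \]
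The matrix $\Pi J$ is symmetric, and expanding gives
\begin{equation}\label{eq:forms}
h^T\Pi Jh=\sum_{ij}w_{ij}(\beta h_i+\alpha h_j)^2,\qquad
h^TBh=\alpha\beta\sum_{ij}w_{ij}(h_i-h_j)^2+\sum_k\kappa_kh_k^2.
\end{equation}
So $B$ is a graph Laplacian plus $\diag(\kappa)$, and $G=B^{-1}\Pi$. Let
$\textsc{Solve}_y(b)$ be the approximation to $Gb$ obtained by applying
Fact~\ref{fact:solver} to $B$ and $\Pi b$ with
\begin{equation}\label{eq:xi}
\xi=\frac1{20}\sqrt{\frac{c}{2(n+\gamma F(y))}}.
\end{equation}
The algorithm is as follows.

\begin{enumerate}
\item Scale $A$ so that its entries sum to $1/50$. Set $y=0$, $t=0$ and
$M=4n/\eps$.
\item While $F(y)<M$, perform a \emph{round}:
\begin{enumerate}
\item set $t\leftarrow t+\Delta$, where
$\Delta=1/\big(50\norm{\textsc{Solve}_y(\one)}{\infty}\big)$;
\item set $y\leftarrow y+\textsc{Solve}_y(r(y,t))$.
\end{enumerate}
\item Repeat step 2(b) another $\lceil\log_2(1/\eps)\rceil$ times, and output
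$x_j=e^{\alpha y_j}$.
\end{enumerate}

\subsection{Analyzing a Newton step}\label{sec:step}
Fix $y$. For $h\in\rr^V$ define the vectors
\[ R(h)=T(y+h)-T(y)-Jh,\qquad \Var(h)=J(h^2)-(Jh)^2. \]
Let $X_k$ be the value of $h$ after one step of the walk from $k$, with $X_k=0$
if the walk dies. Then $X_k$ has mean $(Jh)_k$ and variance $\Var(h)_k$.

\begin{lemma}\label{lem:remainder}
For all $h$ we have $R(h)\ge0$. If $\norm{h}{\infty}\le1/2$, then
$R(h)\le\Var(h)$.
\end{lemma}
\begin{proof}
By definition,
\[ T(y+h)_k-T(y)_k=\log\frac{1+\sum_{ij\ni k}w_{ij}e^{\beta h_i+\alpha h_j}}{1+d_k}. \]
This is at least $(Jh)_k$ by concavity of the logarithm. It is at most
$\log\E e^{X_k}$, because
$e^{\beta h_i+\alpha h_j}\le\beta e^{h_i}+\alpha e^{h_j}+\gamma$. Thus
$R(h)_k\le\log\E e^{Y}$, where $Y=X_k-\E X_k$. If $\norm{h}{\infty}\le1/2$, then
$|Y|\le1$ and $e^Y\le1+Y+Y^2$, so $R(h)_k\le\E Y^2$.
\end{proof}

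Suppose $y^*$ solves \eqref{eq:fixed}. The inequality $R(y^*-y)\ge0$ reads
$(I-J)(y^*-y)\ge r(y,t)$. Since $G\ge0$, we get
\begin{equation}\label{eq:compare}
y^*\ge y+h(y,t)\qquad\text{for every }y.
\end{equation}
If $y$ is also a solution, this says $y^*\ge y$. Uniqueness follows by symmetry.

We measure steps by their size together with their total variance along the
walk:
\[ \norm{h}{y}=\max\Big(\norm{h}{\infty},\ \norm{G\Var(h)}{\infty}^{1/2}\Big). \]
This is a norm, since each coordinate of $G\Var(h)$ is a positive semidefinite
quadratic form in $h$. The next lemma is the key to the analysis. Its bounds
depend on neither the dimension nor the lifetime of the walk.

\begin{lemma}\label{lem:key}
(a) If $b\ge0$, then $\norm{Gb}{y}=\norm{Gb}{\infty}$.

(b) If $\norm{h}{\infty}\le1/2$, then $\norm{G\,R(h)}{y}\le\norm{h}{y}^2$.
\end{lemma}
\begin{proof}
Let $g=Gb$ and $\eta=\norm{g}{\infty}$. As $g\ge0$ and $g-Jg=b\ge0$, we have
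$0\le Jg\le g\le\eta$. Hence $g^2-(Jg)^2\le2\eta(g-Jg)$, and
\[ \Var(g)=g^2-(Jg)^2-(I-J)(g^2)\le(I-J)(2\eta g-g^2). \]
Applying $G$ gives $G\Var(g)\le2\eta g-g^2\le\eta^2$, which proves (a). For (b),
part (a) and Lemma~\ref{lem:remainder} give
$\norm{G\,R(h)}{y}=\norm{G\,R(h)}{\infty}\le\norm{G\Var(h)}{\infty}$.
\end{proof}

Define the \emph{decrement} $\delta(y,t)=\norm{h(y,t)}{y}$. A small decrement
guarantees that there is a solution nearby.

\begin{lemma}\label{lem:near}
If $\delta(y,t)\le\eta\le1/4$, then $t$ is feasible and
$0\le y^*(t)-y-h(y,t)\le4\eta^2$. In particular,
$\norm{y^*(t)-y}{\infty}\le2\eta$.
\end{lemma}
\begin{proof}
Write $h=h(y,t)$. If $\norm{g}{y}\le\eta$, then Lemma~\ref{lem:key}(b) gives
$\norm{G\,R(h+g)}{y}\le4\eta^2\le\eta$. By Brouwer's theorem this ball contains
a point with $g=G\,R(h+g)$, and then $0\le g\le4\eta^2$. We have
$(I-J)(h+g)=r(y,t)+R(h+g)$, which rearranges to $y+h+g=T(y+h+g)+t$.
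\end{proof}

To account for inexact solves, we compare our norm with the one in
Fact~\ref{fact:solver}.

\begin{lemma}\label{lem:norms}
For all $h$, we have
$c\,\norm{h}{y}^2\le\norm{h}{B}^2\le2(n+\gamma F(y))\,\norm{h}{y}^2$.
\end{lemma}
\begin{proof}
By \eqref{eq:forms}, $c\norm{h}{\infty}^2\le\norm{h}{B}^2$. Also, for each $k$,
\[ \pi_k\Var(h)_k\le\pi_k\,\E(X_k-h_k)^2
   =\alpha\beta\sum_{ij\ni k}w_{ij}(h_i-h_j)^2+\kappa_kh_k^2
   \le\norm{h}{B}^2\le\frac{\kappa_k}{c}\norm{h}{B}^2. \]
The matrix $B^{-1}=G\Pi^{-1}$ is non-negative, and $B^{-1}\kappa=\one$. Hence
$G\Var(h)=B^{-1}\Pi\Var(h)\le\norm{h}{B}^2/c$. This proves the first inequality.

By \eqref{eq:forms}, $J$ is self-adjoint for the inner product weighted by
$\pi$, with spectrum in $[0,1]$. So $\pi^T(Jh)^2\le h^T\Pi Jh$. From
$\one^TB=\kappa^T$ we get $\pi^TJ=(\pi-\kappa)^T$ and $\kappa^TG=\pi^T$.
Therefore
\[ \kappa^TG\Var(h)=\pi^T\Var(h)=(\pi-\kappa)^Th^2-\pi^T(Jh)^2
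   \ge\norm{h}{B}^2-\kappa^Th^2. \]
It follows that $\norm{h}{B}^2\le2\norm{h}{y}^2\sum_k\kappa_k$, and
$\sum_k\kappa_k=(\alpha+\beta)(n+\gamma F(y))$.
\end{proof}

With the choice \eqref{eq:xi}, the error $\nu=Gb-\textsc{Solve}_y(b)$ thus
satisfies
\begin{equation}\label{eq:error}
\norm{\nu}{y}\le c^{-1/2}\norm{\nu}{B}\le\tfrac1{20}\norm{Gb}{y}.
\end{equation}

\begin{lemma}\label{lem:halve}
If $\delta(y,t)\le\eta\le1/20$ and $y'=y+\textsc{Solve}_y(r(y,t))$, then
$\delta(y',t)\le\eta/2$.
\end{lemma}
\begin{proof}
Let $y^+=y+h(y,t)$ be the exact Newton iterate, and write $y^+=y'+\nu$. Primes
will denote objects defined at $y'$. By \eqref{eq:error} we have
$\norm{y'-y}{\infty}\le1$, so \eqref{eq:forms} gives $B'\preceq4B$. By
Lemma~\ref{lem:norms} at $y'$ and \eqref{eq:error},
$\norm{\nu}{y'}\le\eta/10$. Then Lemma~\ref{lem:key}(b) gives
$\norm{G'R'(\nu)}{y'}\le\eta^2/100$.

Let $r^+=r(y^+,t)$. Expanding at $y$ shows that $r^+=R(h(y,t))\ge0$. Expanding
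at $y'$ shows that $r^+=r(y',t)-(I-J')\nu+R'(\nu)$, that is,
\begin{equation}\label{eq:newstep}
h(y',t)=G'r^++\nu-G'R'(\nu).
\end{equation}
By \eqref{eq:compare} and Lemma~\ref{lem:near},
$h(y',t)\le y^*(t)-y'\le4\eta^2+\nu$. Hence
$0\le G'r^+\le4\eta^2+\eta^2/100$. Since $r^+\ge0$, Lemma~\ref{lem:key}(a) gives
the same bound for $\norm{G'r^+}{y'}$. Now \eqref{eq:newstep} yields
$\delta(y',t)\le4\eta^2+\eta^2/50+\eta/10\le\eta/2$.
\end{proof}

\subsection{Bounding the number of rounds}\label{sec:count}
We first check that the algorithm stays close to the path, and that each round
makes progress.

\begin{lemma}\label{lem:invariant}
We have $\delta(y,t)\le1/40$ initially and after every round, and
$\delta(y,t)\le1/20$ after step 2(a). A round that starts at $(y,t)$ has
$\Delta\ge1/(60(1+M))$. Moreover, for every feasible $t'>t$ it has
\begin{equation}\label{eq:progress}
\Delta\ge\frac{t'-t}{60\,\big(1+\max_k(y^*(t')_k-y^*(t)_k)\big)}.
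\end{equation}
\end{lemma}
\begin{proof}
Initially $0\le r\le1/50$ and $\norm{\tau}{\infty}\le51/50$, so $\delta\le1/40$
by Lemma~\ref{lem:key}(a). In any round, the same lemma gives
$\norm{\tau}{y}=\norm{\tau}{\infty}$, and then \eqref{eq:error} gives
\[ 1/60\le\Delta\norm{\tau}{\infty}\le1/40. \]
As $h(y,t+\Delta)=h(y,t)+\Delta\tau$, step 2(a) raises the decrement to at most
$1/20$. By Lemma~\ref{lem:halve}, step 2(b) brings it back to at most $1/40$.

The first bound on $\Delta$ follows from $\norm{\tau}{\infty}\le1+M$. For the
second, \eqref{eq:compare} and Lemma~\ref{lem:near} give
\[ y^*(t')\ge y+h(y,t)+(t'-t)\tau\ge y^*(t)-1+(t'-t)\tau. \qedhere \]
\end{proof}

When $p=q$, let $t^*=-\log\norm{A}{p\mapsto p}$ for the scaled matrix. By
Lemma~\ref{lem:sandwich}, every feasible $t$ is at most $t^*$. Some entry of $A$
is at least $1/(50n^2)$, so $t^*\le\log(50n^2)$. We now show that going half way
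to $t^*$ moves the solution by only $O(\log n)$, however close to $t^*$ we
already are.

\begin{lemma}\label{lem:halfway}
Let $p=q$, and let $t\in[0,t^*)$ be feasible. Then $t'=(t+t^*)/2$ is feasible,
and $y^*(t')-y^*(t)\le\log(9n)$.
\end{lemma}
\begin{proof}
Let $\theta=t'-t=t^*-t'$. Iterate the monotone map $y\mapsto T(y)+t'$ starting
from $t'\one$. The iterates increase, so each satisfies $y\le T(y)+t'$. Thus the
sums of $e^y$ over the rows and over the columns are at most $e^{t'}(n+F(y))$.
Since $\alpha+\beta=1$, \eqref{eq:bilinear} gives
$F(y)\le e^{-\theta}(n+F(y))$, that is, $F(y)\le n/(e^\theta-1)$. So the iterates
are bounded. They converge to $y^*(t')$, which obeys the same bound on $F$.

Let $d$ and $d'$ be the degrees at $y^*(t)$ and $y^*(t')$. Let $\rho$ be the
largest coordinate of $e^{y^*(t')-y^*(t)}$, attained at $k$. Then
$d'_k\le\rho d_k$, and \eqref{eq:fixed} gives
\[ e^\theta(1+d_k')=\rho(1+d_k)\ge\rho+d_k'. \]
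Hence $\rho\le e^\theta+(e^\theta-1)d'_k\le e^{t^*/2}+n\le9n$.
\end{proof}

\begin{lemma}\label{lem:rounds}
Let $L=\log(n/\eps)$. The number of rounds is $O(L\log n)$ if $p=q$, and $O(L^2)$
whenever $\gamma\le1/2$. The implied constants are absolute.
\end{lemma}
\begin{proof}
Suppose $p=q$. In every round $t+\Delta$ is feasible, so at its start
$t^*-t\ge\Delta\ge1/(60(1+M))$. By \eqref{eq:progress} and
Lemma~\ref{lem:halfway}, the round multiplies $t^*-t$ by at most
$1-\Omega(1/\log n)$. Initially $t^*-t=O(\log n)$, and the first bound follows.

Now suppose $\gamma\le1/2$, and let $t_0<\dots<t_K$ be the values of $t$ at the
starts of the first $K+1$ rounds. By Lemma~\ref{lem:near},
$F(y^*(t_l))\le2M$ for each $l$. Since $y^*(t_l)\ge t_l\ge0$, we also have
$F(y^*(t_l))\ge e^{t_l/2}/50$. So $t_l=O(L)$, and
\[ 0\le y^*(t_l)\le t_l+\log(1+2M)=O(L). \]
By \eqref{eq:progress} with $t'=t_K$, each of the first $K$ rounds multiplies
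$t_K-t$ by at most $1-\Omega(1/L)$. This difference starts at $O(L)$, and
$t_K-t_{K-1}\ge1/(60(1+M))$. Hence $K=O(L^2)$.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm:main}
Let $A$ be a non-negative matrix with $s$ non-zero entries, let
$1\le p\le q\le\infty$, and let $0<\eps\le1/2$. A vector $x$ with
$f(x)\ge(1-\eps)\norm{A}{\qtop}$ can be found in expected time
\begin{enumerate}
\item[(i)] $\Ot(s\log(1/\eps))$, with a constant depending on $p$ and $q$;
\item[(ii)] $\Ot(s\log^3(1/\eps))$, with an absolute constant.
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Path following.} Suppose $c>0$ and $\gamma\le1/2$, and run the algorithm
of Section~\ref{sec:description}. When step 2 ends, $F(y)\ge M$ and
$\norm{y-y^*(t)}{\infty}\le1/20$, so $F(y^*(t))\ge2n/\eps$. By
Lemmas~\ref{lem:halve} and~\ref{lem:near}, step 3 reduces this distance to at
most $\eps/20$. So the output is correct by Lemma~\ref{lem:sandwich}.

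The point at which the last round starts has $F<M$ and is within $1/10$ of the
final $y^*(t)$. All later points are within $1/20$ of $y^*(t)$. Thus
$F(y)\le2M$ throughout, and by \eqref{eq:xi} each solve takes expected time
\begin{equation}\label{eq:cost}
\Ot\Big(s\log\frac{n+\gamma M}{c}\Big).
\end{equation}
The rest of the work is $O(s)$ per solve.

\emph{Contraction.} Suppose $\gamma>0$. Scale $A$ so that its entries sum to
$M$, and take $t=0$. The rows of $J$ sum to at most $1-\gamma$, so $T$ is a
$(1-\gamma)$-contraction in $\ell_\infty$. Its fixed point satisfies
$0\le y^*\le\gamma^{-1}\log(1+M)$, and hence $F(y^*)\ge M$. Iterating $T$ from
$0$ comes within $\eps/4$ of $y^*$ in time
$O(s\gamma^{-1}\log(n/(\gamma\eps)))$, and Lemma~\ref{lem:sandwich} applies.

\emph{Proof of (i).} If $p<q$, use the contraction. If $p=q\in\{1,\infty\}$, the
norm is the largest column or row sum, attained at a basis vector or at $\one$.
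If $1<p=q<\infty$, use path following. It makes $O(L\log n)$ solves by
Lemma~\ref{lem:rounds}, and \eqref{eq:cost} is $\Ot(s)$ because $\gamma=0$.

\emph{Proof of (ii).} Let $\zeta=\eps/(8\log n)$, and replace $\alpha,\beta$ by
$(1-2\zeta)\alpha+\zeta$ and $(1-2\zeta)\beta+\zeta$. This keeps $\gamma\ge0$ and
makes $c\ge\zeta$. It moves $1/p$ and $1/q$ by at most $\zeta$, so it changes
each value $f(x)$ by a factor of at most $n^{2\zeta}=e^{\eps/4}$. It therefore
suffices to solve the new problem with error $\eps/2$. If $\gamma>1/2$, use the
contraction. Otherwise path following makes $O(L^2)$ solves, and \eqref{eq:cost}
is $\Ot(sL)$.
\end{proof}

\section{Inapproximability results}\label{sec:hard}
We now allow negative entries. The exponents are fixed, and are rational or
infinite. Since $\norm{A}{\qtop}=\norm{A^T}{p'\mapsto q'}$, it will be enough to
treat $2<p<\infty$ and $1<q\le\infty$. In this section $n$ counts Boolean
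variables and $N$ is the dimension of the matrix. We use two known results.

\begin{fact}[\cite{Dinur,PY}]\label{fact:pcp}
There is a polynomial time map from 3CNF formulas with $m$ clauses to 3CNF
formulas on $n\le m(\log m)^{O(1)}$ variables, each occurring in at least one
and at most $O(1)$ clauses, with the following property. Satisfiable formulas
stay satisfiable (the {\sc Yes} case). For an unsatisfiable formula, every
assignment violates a constant fraction of the new clauses (the {\sc No} case).
\end{fact}

Hence there is a constant $0<\mu<1$ such that, in the {\sc No} case, the formula
stays unsatisfiable after we choose any set of at most $\mu n$ variables and
delete the clauses that contain them.

\begin{fact}[\cite{FLM}]\label{fact:embed}
Fix $2<r<\infty$. For all $d$ and $0<\xi<1/2$ there is a matrix $U$ with
$(d/\xi)^{O(1)}$ rows such that
$(1-\xi)\norm{x}{2}\le\norm{Ux}{r}\le\norm{x}{2}$ for all $x\in\rr^d$.
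\end{fact}

A rational such $U$ can be found deterministically in time
$\exp((d/\xi)^{O(1)})$. Indeed, by applying the fact with $\xi/5$, rescaling and
rounding, we see that some matrix with entries on a grid of width
$(\xi/d)^{O(1)}$ in $[-1,1]$ has all its ratios in $[1-0.7\xi,1-0.3\xi]$. We can
enumerate the grid matrices and test each on a $(\xi/d)^{O(1)}$-net of the
sphere.

\subsection{Detecting entanglement}
Let $H=\rr^d$. We call the factors of $H^{\otimes k}$ \emph{registers}. Given a
unit vector $\psi\in H^{\otimes k}$ and one register, view $\psi$ as a matrix
$\Psi$ whose rows are indexed by that register. The eigenvalues
$\lambda_1\ge\dots\ge\lambda_d\ge0$ of $\Psi\Psi^T$ sum to $1$. We call the
register \emph{$\eta$-entangled} if $\lambda_1\le1-\eta$.

Let $U$ be as in Fact~\ref{fact:embed}, with rows $u_z$. Let $\psi_z=\Psi^Tu_z$
be the result of contracting the register with $u_z$. Then
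\begin{equation}\label{eq:peel}
\norm{U^{\otimes k}\psi}{r}^r=\sum_z\norm{U^{\otimes(k-1)}\psi_z}{r}^r.
\end{equation}

\begin{lemma}\label{lem:loss}
We always have $\sum_z\norm{\psi_z}{2}^r\le1$, and so
$\norm{U^{\otimes k}}{2\mapsto r}\le1$. If the register is $\eta$-entangled with
$\eta\le1/2$, then $\sum_z\norm{\psi_z}{2}^r\le1-2c_r\eta$, where $c_r>0$
depends only on $r$.
\end{lemma}
\begin{proof}
Let $g$ be a standard Gaussian vector, and let $m_r=\E|g_1|^r$. Then
\[ \sum_z\norm{\psi_z}{2}^r=\frac{\E\norm{U\Psi g}{r}^r}{m_r}
   \le\frac{\E\norm{\Psi g}{2}^r}{m_r}
   =\frac{\E\big(\sum_i\lambda_ig_i^2\big)^{r/2}}{m_r}=:\Phi(\lambda). \]
The function $\Phi$ is convex and symmetric, and equals $1$ at the vertices of
the simplex. Thus $\Phi\le1$, and the bound on $U^{\otimes k}$ follows from
\eqref{eq:peel} by induction. Since $r>2$, strict convexity gives
$\Phi(\frac12,\frac12,0,\dots)=1-c_r$ with $c_r>0$. If $\lambda_1\le1-\eta$,
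then $\lambda$ is majorized by
\[ (1-\eta,\eta,0,\dots)=(1-2\eta)(1,0,0,\dots)+2\eta(\tfrac12,\tfrac12,0,\dots), \]
and so $\Phi(\lambda)\le1-2c_r\eta$.
\end{proof}

\subsection{Encoding a formula as a subspace}
Take a formula from Fact~\ref{fact:pcp}, with truth values $\pm1$, and a
parameter $2\le b\le n$. By adding unused variables and halving $\mu$, we may
assume that $b$ divides $n$. By repeating literals, we may assume that each
clause has exactly three. Split the variables into blocks of size $b$, and give
each block three registers of dimension $d=b+1$. Their coordinates are indexed
by $0$ and the variables of the block. There are $k=3n/b$ registers in all.

We use the following multilinear forms, which we call \emph{checks}.
\begin{itemize}
\item For any two registers $x,x'$ of one block and all coordinates $i,j$, the
forms $x_ix'_j-x_jx'_i$ and $x_ix'_i-x_0x'_0$.
\item For a clause that is violated when the variables $i_1,i_2,i_3$ take the
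values $\sigma_1,\sigma_2,\sigma_3$, the form
$\prod_{a=1}^3\big(x^{(a)}_0+\sigma_ax^{(a)}_{i_a}\big)$. Here $x^{(a)}$ is the
$a$th register of the block containing $i_a$.
\end{itemize}
Each check is a tensor of Euclidean norm at most $\sqrt8$ on two or three
distinct registers. For a set $W$ of registers, let $S_W\subseteq H^{\otimes W}$
be the subspace of vectors whose contraction with every check inside $W$ is
zero. Contracting a register $w\in W$ with any vector maps $S_W$ into
$S_{W\setminus\{w\}}$. Write $S$ for $S_W$ when $W$ is the set of all registers.

In the {\sc Yes} case, $S$ contains a product vector. We put $(1,\sigma)/\sqrt d$
in each register, where $\sigma$ is the restriction of a satisfying assignment
to the block. In the {\sc No} case we have the following.

\begin{lemma}\label{lem:entangled}
Let $\eta=(500d^2)^{-2}$. In the {\sc No} case, if $W$ omits at most $\mu n/b$
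registers, then every unit vector $\psi\in S_W$ has an $\eta$-entangled register.
\end{lemma}
\begin{proof}
Suppose not. For $w\in W$, let $x^w$ be a top unit eigenvector of the
corresponding matrix $\Psi\Psi^T$, and let $Q_w$ project register $w$ onto $x^w$.
These projections commute, and $\norm{\psi-Q_w\psi}{2}^2\le\eta$.

Let $\phi$ be a check inside $W$, and let $Q$ be the product of the $Q_w$ over
its registers. Then $\norm{\psi-Q\psi}{2}^2\le3\eta$. The vector $Q\psi$ is the
tensor product of the corresponding $x^w$ with a vector of squared norm at least
$1-3\eta$. As $\phi$ annihilates $\psi$, its value on the vectors $x^w$ has
magnitude at most
\[ \sqrt{\frac{24\eta}{1-3\eta}}\le\zeta:=\frac1{100d^2}. \]

Call a block \emph{complete} if its three registers lie in $W$. Let $x$ be the
vector in the first register of a complete block, and let $x'$ be the vector in
either of the others, with its sign chosen so that $\langle x,x'\rangle\ge0$.
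Then
\[ \norm{x-x'}{2}^2\le2\big(1-\langle x,x'\rangle^2\big)
   =\sum_{i,j}(x_ix'_j-x_jx'_i)^2\le d^2\zeta^2. \]
Consequently $|x_i^2-x_0^2|\le\zeta+2d\zeta\le0.03/d$ for all $i$. Since $x$ is
a unit vector, $x_i^2\ge0.94/d$ for all $i$. So the three vectors of the block
have the same sign pattern, and all their coordinates have magnitude at least
$0.9/\sqrt d$.

Give variable $i$ of each complete block the value $\mathrm{sign}(x_0x_i)$. At
most $\mu n$ variables are left unassigned, so some clause on the assigned
variables is violated. Its check has magnitude at least
$(1.8/\sqrt d)^3>\zeta$, a contradiction.
\end{proof}

\subsection{Inapproximability of $\norm{A}{\qtop}$}
\begin{prop}\label{prop:reduction}
Fix $2<p<\infty$ and $1<q\le\infty$. Given a formula from Fact~\ref{fact:pcp}
and $2\le b\le n$, one can construct a rational $N\times N$ matrix with
$N=b^{O(n/b)}$, deterministically and in time $N^{O(1)}+\exp(b^{O(1)})$. Its
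$\qtop$ norm is at least $\tau_C$ in the {\sc Yes} case and at most $\tau_S$ in
the {\sc No} case, for explicit thresholds with
$\tau_C/\tau_S\ge\exp(\Omega(n/b^5))$.
\end{prop}
\begin{proof}
Let $\eta$ be as in Lemma~\ref{lem:entangled}, and let $\xi=c_p\eta\mu/(12p)$.
(We may decrease $c_p$ and $\mu$ to make them rational.) Let $U_r$ be the matrix
of Fact~\ref{fact:embed} for the exponent $r$, and let $P$ be the orthogonal
projection onto $S$. Define
\[ A=U_p^{\otimes k}\,P\,E^{\otimes k},\qquad\text{where }
   E=\begin{cases}d^{1/q-1/2}I&\text{if }q\ge2,\\ U_{q'}^T&\text{if }q<2.\end{cases} \]
Pad $A$ with zeros to make it square. The matrix $P$ is rational and is found by
Gaussian elimination. When $q\ge2$, the scalar factor in $E$ can be moved into
the thresholds. As $1/\xi=O(b^4)$, the size and the time are as claimed.

We need two properties of $E$. First, $\norm{E^{\otimes k}}{q\mapsto2}\le1$. This
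is H\"older's inequality for $q\ge2$, and the dual of Lemma~\ref{lem:loss} for
$q<2$. Second, every $x\in\{\pm1/\sqrt d\}^d$ equals $Ev$ for some $v$ with
$\norm{v}{q}\le1/(1-\xi)$. This is immediate for $q\ge2$. For $q<2$, the
functional $U_{q'}u\mapsto\langle x,u\rangle$ has norm at most $1/(1-\xi)$ on a
subspace of $\ell_{q'}$, and we let $v$ be its Hahn--Banach extension.

\medskip\noindent{\bf Completeness.} Take such a preimage for each factor of the
product vector in $S$, and apply $A$ to their tensor product. Since $\ell_p$ and
$\ell_q$ norms multiply on product vectors,
\[ \norm{A}{\qtop}\ge(1-\xi)^{2k}\ge e^{-4\xi k}=:\tau_C. \]

\noindent{\bf Soundness.} Let $\Gamma_l$ be the maximum of
$\norm{U_p^{\otimes W}\psi}{p}^p$ over all sets $W$ omitting $l$ registers and
all $\psi\in S_W$ with $\norm{\psi}{2}\le1$. We have $\Gamma_l\le1$ by
Lemma~\ref{lem:loss}. If $l\le\mu n/b$, then a unit vector $\psi\in S_W$ has an
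$\eta$-entangled register $w$ by Lemma~\ref{lem:entangled}. Apply
\eqref{eq:peel} to this register. Each $\psi_z$ lies in $S_{W\setminus\{w\}}$, so
Lemma~\ref{lem:loss} gives $\Gamma_l\le(1-2c_p\eta)\Gamma_{l+1}$. Therefore
\[ \norm{A}{\qtop}\le\Gamma_0^{1/p}\le\exp\Big(-\frac{2c_p\eta\mu n}{pb}\Big)
   =e^{-8\xi k}=:\tau_S. \]
The ratio of the thresholds is $e^{4\xi k}=\exp(\Omega(n/b^5))$.
\end{proof}

\begin{theorem}\label{thm:hard}
Fix $q>1$ and $p<\infty$ such that $p>2$ or $q<2$, and fix $0<\eps<1$. Under weak
ETH, no polynomial time algorithm approximates the $\qtop$ norm of $N\times N$
matrices within a factor $2^{(\log N)^{1-\eps}}$.
\end{theorem}
\begin{proof}
By duality we may assume $2<p<\infty$ and $q>1$. Apply
Proposition~\ref{prop:reduction} with $b=\lceil n^\delta\rceil$. Here
$\delta<\eps/5$ is a positive constant small enough that the term
$\exp(b^{O(1)})$ is $\exp(O(\sqrt n))$. Then $\log N=O(n^{1-\delta}\log n)$. For
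large $n$, the gap $\exp(\Omega(n^{1-5\delta}))$ exceeds the square of
$2^{(\log N)^{1-\eps}}$. An approximation algorithm would therefore decide the
original formula in time $\exp(O(n^{1-\delta}\log n))+m^{O(1)}$. Since
$n\le m(\log m)^{O(1)}$, this is $2^{O(m^{1-\delta/2})}$, contrary to weak ETH.
\end{proof}

\end{document}
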